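\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\Ker}{\mathcal{K}}
\newcommand{\Bis}{\operatorname{Bis}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Sharp pinching and strong pseudoconvexity]{Sharp Pinching Characterizations of Strong Pseudoconvexity on Pseudoconvex Domains in $\mathbb{C}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
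\subjclass[2020]{32T15, 32T25, 32Q05, 53C20}
\keywords{Strong pseudoconvexity, Holomorphic sectional curvature, Bisectional curvature, Finite type, Squeezing function}

\begin{abstract}
We prove that a smoothly bounded domain in $\C^n$, $n\geq2$, is strongly pseudoconvex if and only if it carries a complete K\"ahler metric whose holomorphic sectional curvature is negative and strictly $\frac34$-pinched near the boundary. The constant $\frac34$ is optimal in every dimension. Neither convexity nor finite type is assumed. More generally, bisectional curvature between $-a$ and $-b<0$ near the boundary forces the D'Angelo type to be at most $a/b$. This bound is sharp, and it proves one direction of a conjecture of Bracci, Gaussier and Zimmer. We also obtain gap theorems for the squeezing function, the quotient invariant and the ratios of invariant metrics on all bounded pseudoconvex domains with $C^{2,\alpha}$ boundary.
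\end{abstract}

\maketitle

\section{Introduction}
Strong pseudoconvexity, the positivity of the Levi form, is a condition on the way a domain sits in $\C^n$. It nevertheless leaves a clear trace on the intrinsic geometry: close to the boundary, the biholomorphic invariants of the domain approach those of the unit ball. The next theorem collects results of this kind from \cite{DGZ,DFW,KY,Kle,Wong}; see \cite[Theorem 1.1]{LPW}. The notation is recalled in Section \ref{sec2}, and $n\geq2$ throughout.

\begin{thm}\label{known}
Let $\Omega\subset\C^n$ be a bounded strongly pseudoconvex domain with $C^2$ boundary. As $z\to\partial\Omega$, uniformly in $v\neq0$,
\[
s_\Omega(z)\to1,\qquad \frac{M^C_\Omega(z)}{M^K_\Omega(z)}\to1,\qquad \frac{C_\Omega(z,v)}{K_\Omega(z,v)}\to1,\qquad \frac{B_\Omega(z,v)}{K_\Omega(z,v)}\to\sqrt{n+1},
\]
and the holomorphic sectional curvature of the Bergman metric tends to $-\frac{4}{n+1}$.
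\end{thm}

The converse fails for $C^2$ boundaries, by an example of Forn\ae ss and Wold \cite{FW}. For convex domains with $C^{2,\alpha}$ boundary it holds with a gap. Zimmer \cite{Zim} showed that it suffices to have $s_\Omega\geq1-\epsilon(n,\alpha)$ near the boundary, and Borah and Kar \cite{BK} gave an analogue for the quotient of volume elements. For nonconvex domains, the condition $s_\Omega\to1$ was treated by Joo and Kim \cite{JK} for finite type in $\C^2$, and by Nikolov \cite{Nik} at h-extendible points. Recently Qin \cite{Qin} removed the type assumption: a $C^{2,\alpha}$ boundary point of a bounded pseudoconvex domain is strongly pseudoconvex if $s_\Omega\to1$ along the normal. As noted there, that theorem does not provide a uniform gap.

Less is known when only a curvature condition is given. Bracci, Gaussier and Zimmer \cite{BGZ} studied convex domains with a complete K\"ahler metric. They proved that negatively pinched bisectional curvature near a smooth boundary implies finite type, and that sufficiently tight pinching of the holomorphic sectional curvature near a $C^{2,\alpha}$ boundary of a bounded convex domain implies strong pseudoconvexity. Their pinching constant is not explicit. They conjectured that negatively pinched bisectional curvature characterizes finite type among all smoothly bounded pseudoconvex domains. They also asked whether every bounded domain with $C^k$ boundary, $k>2$, and with a complete K\"ahler metric satisfying $H(g)\to-c<0$ is strongly pseudoconvex. Liu, Pu and Wang \cite[Theorem 1.2]{LPW} answered this question, and proved a converse of Theorem \ref{known}, for smoothly bounded pseudoconvex domains of finite type in $\C^2$.

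Our main theorem removes the restrictions on the dimension and the type from the theorem of Liu, Pu and Wang, replaces each limit by a gap, and determines the optimal gap for curvature. We write $\mathcal{C}^\gamma$ for the class $C^{2,\gamma-2}$ if $2<\gamma\leq3$, and for $C^{3,\gamma-3}$ if $3<\gamma\leq4$. ``Near $\partial\Omega$'' means outside a compact subset of $\Omega$.

\begin{thm}\label{main}
Let $2<\gamma\leq4$. There is $\epsilon=\epsilon(n,\gamma)>0$ such that, for every bounded pseudoconvex domain $\Omega\subset\C^n$ with $\mathcal{C}^\gamma$ boundary, the following are equivalent.

(1) $\Omega$ is strongly pseudoconvex.

(2) $s_\Omega\geq1-\epsilon$ near $\partial\Omega$.

(3) $M^C_\Omega/M^K_\Omega\geq1-\epsilon$ near $\partial\Omega$.

(4) $\frac{C_\Omega(z,v)}{K_\Omega(z,v)}\geq1-\epsilon$ and $\left|\frac{B_\Omega(z,v)}{\sqrt{n+1}\,K_\Omega(z,v)}-1\right|\leq\epsilon$ for $z$ near $\partial\Omega$ and all $v\neq0$.

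(5) There are a complete K\"ahler metric $g$ on $\Omega$ and constants $a>0$ and $\lambda>\frac12+\frac1\gamma$ such that
\[
-a\leq H(g)\leq-\lambda a\quad\text{near }\partial\Omega.
\]

(6) There are a complete K\"ahler metric $g$ on $\Omega$ and constants $0<a<\gamma b$ such that $H(g)\geq-a$ and $\Bis(g)\leq-b$ near $\partial\Omega$.
\end{thm}

For a smooth boundary we may take $\gamma=4$, so (5) is strict $\frac34$-pinching and (6) covers strict $\frac14$-pinching of the bisectional curvature. A domain with $C^1$ boundary that carries a complete K\"ahler metric is pseudoconvex, by a theorem of Ohsawa \cite{Oh1}. Hence pseudoconvexity need not be assumed in (5) and (6), and the question of \cite{BGZ} has an affirmative answer. The constant $\epsilon$ in (2)--(4) comes from a compactness argument and is not explicit. Conditions (2) and (3) can be localized (Remark \ref{local}), though we need them on a neighbourhood of the boundary point, while Qin needs his limit only along the normal.

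Theorem \ref{main} rests on the following local estimate, which holds for any pinching constants.

\begin{thm}\label{type}
Let $\Omega\subset\C^n$ be a pseudoconvex domain whose boundary is $C^2$ near $p\in\partial\Omega$, and let $g$ be a complete K\"ahler metric on $\Omega$. Suppose that near $p$ the metric $g$ dominates a positive multiple of the Euclidean metric and satisfies
\[
H(g)\geq-a,\qquad \Bis(g)\leq-b<0.
\]
Then for every $0<\kappa<b/a$ there is $c>0$ such that
\begin{equation}\label{holder}
|v|_{g(z)}\geq c\,\frac{|v|}{\delta_\Omega(z)^{\kappa}}
\end{equation}
for all $z\in\Omega$ near $p$ and $v\in\C^n$. Moreover, the type of $\partial\Omega$ at $p$ is at most $a/b$.
\end{thm}

This gives the necessity of finite type in the conjecture of \cite{BGZ}. We do not address the existence part of that conjecture.

\begin{cor}\label{conj}
Let $\Omega\subset\C^n$ be a smoothly bounded domain with a complete K\"ahler metric $g$ such that $-a\leq\Bis(g)\leq-b<0$ near $\partial\Omega$. Then $\Omega$ is pseudoconvex of D'Angelo type at most $a/b$.
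\end{cor}

The next proposition shows that the thresholds in (5) and (6), and the bound $a/b$ in Theorem \ref{type}, cannot be improved in any dimension.

\begin{proposition}\label{sharp}
For each $\gamma>2$, the domain
\[
E_\gamma=\{(z,w)\in\C^{n-1}\times\C:|z|^2+|w|^\gamma<1\}
\]
has a complete K\"ahler metric $g$ with $-4\leq H(g)\leq-4\left(\frac12+\frac1\gamma\right)$ and $\Bis(g)\leq-\frac4\gamma$.
\end{proposition}

Indeed, $E_\gamma$ has weakly pseudoconvex points of type $\gamma$, and its boundary is $\mathcal{C}^\gamma$ when $\gamma\leq4$. In particular the real-analytic domain $E_4$ carries a complete K\"ahler metric with $-4\leq H(g)\leq-3$.

A domain covered by the ball inherits a complete K\"ahler metric of constant negative holomorphic sectional curvature. So (5) also yields the following extension of \cite[Proposition 1.3]{LPW}.

\begin{cor}
A bounded domain in $\C^n$ with $C^{2,\alpha}$ boundary, $\alpha>0$, whose universal cover is biholomorphic to the unit ball is strongly pseudoconvex.
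\end{cor}

Section \ref{sec2} contains the background material. In Section \ref{sec3} we prove Theorem \ref{type}. In place of the scaling method of \cite{BGZ,LPW}, we push analytic discs into the domain and measure how fast negative curvature contracts them. Section \ref{sec4} contains the proofs of Theorem \ref{main}, Corollary \ref{conj} and Proposition \ref{sharp}.

\section{Preliminaries}\label{sec2}
\subsection{Notations}
(1) We write $|\cdot|$ for the Euclidean norm, $B_r(z)$ for Euclidean balls, $\B^n$ for the unit ball, $\D$ for the unit disc and $\Delta$ for the Laplacian on $\C$. The Euclidean distance from $z\in\Omega$ to $\partial\Omega$ is $\delta(z)=\delta_\Omega(z)$.

(2) Vectors of $\C^n$ are regarded as real tangent vectors, with $Jv=iv$. A K\"ahler metric $g$ has norm $|v|_g$, distance $d_g$ and balls $B_g(x,r)$.

(3) For a real $C^2$ function $f$ put
\[
Df(v)=2\sum f_{z_j}v_j=df(v)-i\,df(Jv),\qquad \Lv f(v)=4\sum f_{z_j\bar z_k}v_j\bar v_k.
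\]
Then $\Lv(\chi\circ f)=\chi'(f)\Lv f+\chi''(f)|Df|^2$. For any K\"ahler metric,
\[
\Lv f(v)=\operatorname{Hess}f(v,v)+\operatorname{Hess}f(Jv,Jv).
\]

(4) Let $\rho$ be a defining function near $p\in\partial\Omega$. The \emph{type} at $p$ is the supremum of the numbers $m>0$ for which some nonconstant holomorphic germ $\varphi:(\C,0)\to(\C^n,p)$ satisfies $\rho\circ\varphi=O(|\varphi-p|^m)$. For a smooth boundary this is the D'Angelo type.

\subsection{The Intrinsic Invariants}
Let $\Omega$ be a bounded domain. Its Kobayashi and Carath\'eodory metrics and volume elements are
\begin{align*}
K_\Omega(z,v)&=\inf\{|\xi|:\varphi\in\operatorname{Hol}(\D,\Omega),\ \varphi(0)=z,\ \xi\varphi'(0)=v\},\\
C_\Omega(z,v)&=\sup\{|df_z(v)|:f\in\operatorname{Hol}(\Omega,\D),\ f(z)=0\},\\
M^K_\Omega(z)&=\inf\{|\det F'(0)|^{-2}:F\in\operatorname{Hol}(\B^n,\Omega),\ F(0)=z\},\\
M^C_\Omega(z)&=\sup\{|\det f'(z)|^{2}:f\in\operatorname{Hol}(\Omega,\B^n),\ f(z)=0\}.
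\end{align*}
The quotient invariant is $q_\Omega=M^C_\Omega/M^K_\Omega$. The squeezing function $s_\Omega(z)$ is the supremum of the radii $r$ for which some injective holomorphic $f:\Omega\to\B^n$ has $f(z)=0$ and $B_r(0)\subset f(\Omega)$. The definitions and the Schwarz lemma give
\begin{equation}\label{sq}
C_\Omega\leq K_\Omega,\qquad s_\Omega^{2n}\leq q_\Omega\leq1.
\end{equation}

Let $\Ker_\Omega$ be the Bergman kernel and $B_\Omega$ the Bergman metric, so that $B_\Omega(z,v)^2=\sum\partial_j\bar\partial_k\log\Ker_\Omega(z,z)\,v_j\bar v_k$. We denote by $g_\Omega$ the K\"ahler metric with norm $B_\Omega/\sqrt{n+1}$. Thus $g_{\B^n}$ has holomorphic sectional curvature $-4$. The metric $g_\Omega$ is complete if $\Omega$ is pseudoconvex with $C^1$ boundary \cite{Oh2}.

B\l ocki and Zwonek \cite{BZ} proved that a pseudoconvex domain satisfies $\Ker_\Omega(z,z)\geq1/\operatorname{vol}(I_z)$. Here
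\[
I_z=\Big\{v:\limsup_{\zeta\to0}\big(G_z(z+\zeta v)-\log|\zeta|\big)<0\Big\}
\]
and $G_z$ is the pluricomplex Green function with pole $z$. If $f:\Omega\to\B^n$ is holomorphic and $f(z)=0$, then $G_z\geq\log|f|$, so $f'(z)I_z\subset\B^n$. Composing with automorphisms of the ball, we obtain
\begin{equation}\label{suita}
\Ker_\Omega(z,z)\geq\Ker_{\B^n}(f(z),f(z))\,|\det f'(z)|^2\quad\text{for all }f\in\operatorname{Hol}(\Omega,\B^n).
\end{equation}

\subsection{Holomorphic Sectional and Bisectional Curvature}
For a K\"ahler metric $g$ with curvature tensor $R$, put
\[
\Bis(g)(v,w)=\frac{R(v,Jv,w,Jw)}{|v|_g^2|w|_g^2},\qquad H(g)(v)=\Bis(g)(v,v).
\]
The sign is such that $H(g)(v)$ is the sectional curvature of the plane spanned by $v$ and $Jv$. By polarization, a bound for $|H(g)|$ gives a bound for $|R|$. The following inequalities go back to Berger \cite{Ber}.

\begin{lemma}\label{berger}
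Let $a,b,\lambda>0$. At any point of a K\"ahler manifold of dimension $n\geq2$:

(1) if $-a\leq H\leq-\lambda a$, then $\Bis\leq-(\lambda-\frac12)a$;

(2) if $H\geq-a$ and $\Bis\leq-b$, then $b\leq a/2$.
\end{lemma}

\begin{proof}
For unit vectors $v,w$ and $s>0$, the K\"ahler symmetries give
\[
\frac1{2\pi}\int_0^{2\pi}H(v+se^{i\theta}w)\,|v+se^{i\theta}w|_g^4\,d\theta=H(v)+4s^2\Bis(v,w)+s^4H(w).
\]
For (1) take $s=1$. The mean of $|v+e^{i\theta}w|_g^4$ is at least $4$, so $4\Bis(v,w)\leq-4\lambda a+2a$. For (2) let $v$ minimize $H$ and let $w$ be orthogonal to $v$ and $Jv$. The left side is at least $(1+s^2)^2H(v)$. Letting $s\to0$ gives $\Bis(v,w)\geq H(v)/2\geq-a/2$.
\end{proof}

Let $u$ be a holomorphic curve and $\sigma$ a holomorphic vector field along it. Since curvature decreases in holomorphic subbundles, away from the zeros of $\sigma$ we have
\begin{equation}\label{sub}
\Delta\log|\sigma|_g\geq-\Bis(g)(u',\sigma)\,|u'|_g^2.
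\end{equation}
In particular the Gaussian curvature of $u^*g$ is at most $H(g)(u')$. Given a point and a tangent vector, equality holds at that point for the corresponding line in holomorphic normal coordinates. If $H(g)\leq-b$ along $u(\D)$, the Ahlfors--Schwarz lemma gives
\begin{equation}\label{ahlfors}
|u'(\zeta)|_g\leq\frac{2}{\sqrt b\,(1-|\zeta|^2)}.
\end{equation}

\begin{rmk}\label{yau}
Let $g$ be a complete K\"ahler metric on a bounded domain $\Omega$, with $H(g)$ bounded near $\partial\Omega$. Then its Ricci curvature is bounded on $\Omega$. Yau's Schwarz lemma \cite{Yau}, applied to the coordinate functions, shows that $g$ dominates a positive multiple of the Euclidean metric.
\end{rmk}

\subsection{Quasi-coordinates}
The next lemma is known; see \cite[Proposition 1.2]{TY} and \cite[Theorem 9]{WY}. We recall the argument to make clear that it is local and uses no derivatives of the curvature.

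\begin{lemma}\label{chart}
Let $g$ be a complete K\"ahler metric on an $n$-dimensional manifold, with $|R|\leq\Lambda$ on $B_g(x,r)$. There is a holomorphic map $\psi:\B^n\to B_g(x,r)$ with $\psi(0)=x$ and
\[
A_0^{-1}|v|\leq|d\psi(v)|_g\leq A_0|v|\quad\text{on }\B^n,
\]
where $A_0$ depends only on $n,\Lambda,r$.
\end{lemma}

\begin{proof}
All constants depend only on $n,\Lambda,r$. Pull back $g$ and $J$ by $\exp_x$ to a small ball $N$ of fixed radius in the tangent space, and let $\varrho$ be the distance from its centre. By Hessian comparison, $\Lv\varrho^2\geq|\cdot|_g^2$ and $\Lv\log\varrho\geq-C|\cdot|_g^2$. In particular $N$ is Stein. By the Jacobi field estimates, unitary linear coordinates $l_j$ on the tangent space satisfy $|\bar\partial l_j|\leq C\varrho^2$.

H\"ormander's theorem with weight $(2n+2)\log\varrho+C'\varrho^2$ gives smooth $u_j$ with $\bar\partial u_j=\bar\partial l_j$ and $\int_N|u_j|^2\varrho^{-2n-2}\leq C$. Thus $u_j$ and $du_j$ vanish at $0$. The map $f=(l_j-u_j)_j$ is holomorphic and bounded in $L^2$, and $df_0$ is unitary. Its components are harmonic, so they are bounded in $C^2$ in harmonic coordinates of fixed size about $0$ \cite{JoK}. Hence $f$ has a uniformly bi-Lipschitz inverse on a ball $B_c(0)$ of fixed radius. Put $\psi(\zeta)=\exp_x(f^{-1}(c\zeta))$.
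\end{proof}

\section{Pseudoconvex domains with negatively pinched metrics}\label{sec3}
In this section $\Omega,p,g,a,b$ are as in Theorem \ref{type}. The quantity to be estimated is
\[
\mu(z)=\max\{|v|:|v|_{g(z)}=1\}.
\]
Let $\rho$ be the signed distance to $\partial\Omega$, equal to $-\delta$ in $\Omega$, and put $U_k=B_{2^{-k}d}(p)$. We fix $d>0$ so small that $\rho$ is $C^2$ near $\overline{U_0}$, and that on $U_0\cap\Omega$ the curvature bounds hold and $\mu\leq C_0$ for some constant $C_0$. There is $L>0$ such that
\begin{align}
|\rho(z+v)-\rho(z)-\re D\rho_z(v)|&\leq L|v|^2&&(z,\ z+v\in U_0),\label{taylor}\\
\Lv\rho_z(v)&\geq-L|v|\,|D\rho_z(v)|&&(z\in U_0\cap\Omega,\ v\in\C^n).\label{oka}
\end{align}
To see \eqref{oka}, recall that $-\log\delta$ is plurisubharmonic by Oka's lemma, so $\Lv\rho\geq0$ on $\ker D\rho$. The component of $v$ orthogonal to this kernel has length $|D\rho(v)|$.

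Fix $0<r_1<\min\{1,d/(4C_0)\}$. Then $\overline{B_g(x,2r_1)}\subset U_0$ for $x\in U_1\cap\Omega$. Below, $c$ and $C$ denote positive constants that do not depend on the points considered or on the small parameter $\tau$.

\subsection{A Lower Bound for the Distance}
We first use the lower curvature bound. The following Hopf-type lemma combines the Hessian comparison behind G.~Liu's three circle theorem \cite{Liu} with the Diederich--Forn\ae ss computation \cite{DF} for powers of $\delta$. A similar $\log\log$ loss appears in B\l ocki's estimate for the Bergman distance \cite{Blo}.

\begin{lemma}\label{hopf}
There are $C,t_0>0$ with the following property. Let $x\in U_1\cap\Omega$ with $\delta(x)\leq t_0$, let $R>0$ and $0<\theta\leq C_0$. Suppose that $\overline{B_g(x,R+r_1)}\subset U_0$ and that $\mu\leq\theta$ on this closed ball. Then, whenever $d_g(x,y)\leq R$,
\[
\log\frac{\delta(x)}{\delta(y)}\leq(\sqrt a+L\theta)R+C\log\log\frac1{\delta(x)}.
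\]
\end{lemma}

\begin{proof}
Put $r=d_g(x,\cdot)$, $R'=R+r_1$ and $r_0=\delta(x)/(2C_0)$, so that $r_0<r_1$ if $t_0$ is small. On $\{r\leq r_0\}$ we have $\delta\geq\delta(x)/2$, so we may assume $r(y)>r_0$. The positive function $\Gamma(s)=\log\coth(\sqrt a\,s/2)$ satisfies
\begin{equation}\label{gamma}
-\Gamma'=\frac{\sqrt a}{\sinh(\sqrt a\,s)}=\sqrt a\sinh\Gamma\geq\sqrt a\,\Gamma,\qquad \Gamma''+\sqrt a\coth(\sqrt a\,s)\,\Gamma'=0.
\end{equation}
Let $\eta=\sqrt a/(\sqrt a+L\theta)$ and $A=(\delta(x)/2)^\eta/\Gamma(r_0)$. We claim that
\[
F=\delta^\eta-A\big(\Gamma(r)-\Gamma(R')\big)\geq0\quad\text{on }\{r_0\leq r\leq R'\}.
\]
This set is compact because $g$ is complete, and $F\geq0$ where $r=r_0$ or $r=R'$. Suppose that $F$ has a negative minimum at $y_0$. Put $s=r(y_0)$, let $\mathbf c:[0,s]\to\Omega$ be a minimizing unit speed geodesic from $x$ to $y_0$, and let $e=\mathbf c'(s)$.

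We use Calabi's trick. For small $t>0$, the function $\tilde r=t+d_g(\mathbf c(t),\cdot)$ is smooth near $y_0$, and $\tilde r\geq r$ with equality at $y_0$. There $D\tilde r(e)=1$ and $\operatorname{Hess}\tilde r(e,e)=0$. The field $J\mathbf c'$ is parallel, and the plane it spans with $\mathbf c'$ has curvature at least $-a$. The index lemma, applied to the field $\sinh(\sqrt a(\cdot-t))J\mathbf c'$ on $[t,s]$, therefore gives
\[
\Lv\tilde r(e)=\operatorname{Hess}\tilde r(Je,Je)\leq\sqrt a\coth(\sqrt a(s-t)).
\]
As $\Gamma$ is decreasing, $\delta^\eta-A\Gamma(\tilde r)$ has a local minimum at $y_0$. The first derivative test, the inequality $\delta(y_0)^\eta<A\Gamma(s)$ and \eqref{gamma} show that at $y_0$
\[
P:=\frac{D\rho(e)}{\delta}=\frac{-A\Gamma'(s)}{\eta\,\delta^\eta}>\frac{\sqrt a}{\eta}.
\]
The second derivative test gives
\[
\Lv(\delta^\eta)(e)\geq A\big(\Gamma''(s)+\sqrt a\coth(\sqrt a(s-t))\Gamma'(s)\big),
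\]
and letting $t\to0$ we get $\Lv(\delta^\eta)(e)\geq0$. On the other hand $|e|\leq\theta$ and $(1-\eta)\sqrt a/\eta=L\theta$, so \eqref{oka} yields
\[
\Lv(\delta^\eta)(e)=-\eta\delta^{\eta-1}\Lv\rho(e)-\eta(1-\eta)\delta^\eta P^2\leq\eta\delta^\eta P\big(L\theta-(1-\eta)P\big)<0.
\]
This contradiction proves the claim.

It follows that $\delta(y)^\eta\geq A(\Gamma(R)-\Gamma(R'))\geq Ar_1|\Gamma'(R')|\geq cAe^{-\sqrt aR}$. Now take logarithms, and use $\Gamma(r_0)\leq C\log(1/\delta(x))$ and $1/\eta\leq1+LC_0/\sqrt a$.
\end{proof}

\begin{defn}
Let $k\geq1$, $0<\varepsilon\leq\frac14$, and let $\tau>0$ be small. We denote by $\ell_k(\tau,\varepsilon)$ the infimum of the $g$-lengths of curves in $U_k\cap\Omega$ that join a point with $\delta\geq\tau^{1+\varepsilon}$ to a point with $\delta\leq\tau^{2-\varepsilon}$. We always write $T=\log(1/\tau)$.
\end{defn}

Such a curve contains an arc that runs from the level $\delta=\tau^{1+\varepsilon}$ to the level $\delta=\tau^{2-\varepsilon}$ and stays between them. Let $\ell$ be its length, and suppose that the hypotheses of Lemma \ref{hopf} hold with the same $R$ and $\theta$ at all of its points. Cut it into at most $\ell/R+1$ pieces of length at most $R$. Adding the estimates for the pieces gives
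\begin{equation}\label{cut}
(1-2\varepsilon)T\leq\Big(\frac\ell R+1\Big)\big((\sqrt a+L\theta)R+C\log T\big).
\end{equation}
In $U_1$ we can always take $R=r_1$ and $\theta=C_0$. Hence, for small $\tau$,
\begin{equation}\label{rough}
\ell_1(\tau,\tfrac14)\geq c\,\frac{T}{\log T}.
\end{equation}

\subsection{Pushing Analytic Discs}
We now move an analytic disc into $\Omega$ with a complex parameter $s$. The parameter must range over a full disc tangent to the imaginary axis, so the rotation of the normal along the analytic disc has to be compensated. For discs lying in the boundary, this rotation was studied by Bedford and Forn\ae ss \cite{BF}, and a holomorphic normalization of the conormal is also used in \cite{Qin}.

\begin{lemma}\label{push}
There are constants $c_1,M>0$ with the following property. Put $W=\{s\in\C:M|s|^2<\re s\}$. Let $z\in U_2\cap\Omega$ with $\delta(z)=\tau^2$ sufficiently small, and let $|v|_{g(z)}=1$. Then there is a holomorphic map $G:\D\times W\to U_0\cap\Omega$ such that, for all $s\in W$,

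(1) $|G(0,s)-z|=|s|$ and $|\partial_\zeta G(0,s)-c_1v|\leq2|s|$;

(2) $|\delta(G(0,s))-\re s|\leq C(\tau^2+|s|^2)$.
\end{lemma}

\begin{proof}
Let $\psi:\B^n\to B_g(z,r_1)$ be given by Lemma \ref{chart}, and put
\[
\varphi(\zeta)=\psi\big(c_1\zeta\,(d\psi_0)^{-1}v\big).
\]
For small $c_1$ this is a holomorphic map from a neighbourhood of $\overline\D$ into $U_1\cap\Omega$, with $\varphi(0)=z$, $\varphi'(0)=c_1v$ and $|\varphi'|\leq C_0A_0^2c_1$.

Let $\nu=-\nabla\rho(z)$, a Euclidean unit vector, and let $\alpha(\zeta)=-D\rho_{\varphi(\zeta)}(\nu)$. Then $\alpha(0)=1$, and $\alpha$ has Lipschitz constant $O(c_1)$ on $\overline\D$. Let $h$ be the holomorphic function on $\D$ with $h(0)\in\mathbb R$ whose real part has boundary values $\arg\alpha$. By Privalov's theorem, $h$ is continuous on $\overline\D$ and $\sup|h|=O(c_1)$. Fix $c_1$ so that $|\alpha-1|\leq\frac12$ and $|h|\leq\frac12$. Then $E=e^{-ih}$ satisfies $\frac12\leq|E|\leq2$, and on $\partial\D$ the product $\alpha E$ is real and at least $\frac14$. Define
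\[
G(\zeta,s)=\varphi(\zeta)+sE(\zeta)\nu.
\]
Fix $M\geq16L$ so large that $G(\overline\D\times\overline W)\subset U_0$. Statement (1) holds since $|E(0)|=1$ and $|E'(0)|\leq2$.

For $|\zeta|=1$ and $s\in\overline W$, inequality \eqref{taylor} gives
\[
\rho(G(\zeta,s))\leq\rho(\varphi(\zeta))-\tfrac14\re s+4L|s|^2\leq\rho(\varphi(\zeta))<0.
\]
The set of $s\in\overline W$ with $G(\overline\D,s)\subset\Omega$ is relatively open and contains $0$. For such $s$, the maximum principle for $-\log\delta$ gives $\delta(G(\cdot,s))\geq\min_{\partial\D}\delta\circ\varphi>0$, so the set is also closed. Hence $G(\overline\D\times\overline W)\subset\Omega$.

Write $\vartheta=h(0)$. By \eqref{taylor}, for $s\in\overline W$,
\begin{equation}\label{depth}
0<\delta(G(0,s))=\tau^2+\cos\vartheta\,\re s+\sin\vartheta\,\im s+O(|s|^2).
\end{equation}
The two points $s=M\tau^2\pm i\tau\sqrt{1-M^2\tau^2}$ lie on $\partial W$. Inserting them gives $|\vartheta|\leq C\tau$, and then (2) follows from \eqref{depth}.
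\end{proof}

The upper curvature bound now lets us compare $\mu$ at depth $\tau^2$ with $\mu$ at depth $\tau$. The idea of playing negative bisectional curvature against the Schwarz lemma on a product of discs is due to Yang \cite{Yang}. What we need is a quantitative form of it.

\begin{proposition}\label{step}
Fix $k\geq1$ and $0<\varepsilon\leq\frac14$. If $z\in U_{k+1}\cap\Omega$ and $\delta(z)=\tau^2$ is sufficiently small, there is $z'\in\Omega$ with $|z'-z|\leq\tau$, $\tau/2\leq\delta(z')\leq2\tau$ and
\[
\mu(z)\leq C\tau+C\exp\Big(-(1-\varepsilon)\,b\,\frac{\ell_k(\tau,\varepsilon)^2}{T}\Big)\mu(z').
\]
\end{proposition}

\begin{proof}
Choose $v$ with $|v|_{g(z)}=1$ and $|v|=\mu(z)$, and let $G$ be given by Lemma \ref{push}. The function
\[
\chi(\xi)=\Big(M+\frac1\tau\cdot\frac{1+\xi}{1-\xi}\Big)^{-1}
\]
maps $\D$ onto $W=\{\re(1/s)>M\}$. Put
\[
u(\xi)=G(0,\chi(\xi)),\qquad\sigma(\xi)=\partial_\zeta G(0,\chi(\xi)),\qquad z'=u(0).
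\]
Since $\chi(0)=\tau/(1+M\tau)$, Lemma \ref{push} gives the stated bounds for $|z'-z|$ and $\delta(z')$, and also
\begin{equation}\label{eucl}
c_1\mu(z)\leq2\tau+|\sigma(0)|\leq2\tau+\mu(z')\,|\sigma(0)|_g.
\end{equation}

It remains to estimate $|\sigma(0)|_g$, and we may assume $\sigma(0)\neq0$. By \eqref{ahlfors} for the discs $G(\cdot,s)$, we have $|\sigma|_g\leq2/\sqrt b$ on $\D$. By \eqref{sub}, the function $\log|\sigma|_g$ is subharmonic, with $\Delta\log|\sigma|_g\geq b|u'|_g^2$ as distributions. Jensen's formula gives
\begin{equation}\label{jensen}
\log|\sigma(0)|_g\leq\log\frac2{\sqrt b}-\frac b{2\pi}\int_0^{2\pi}\!\!\int_0^1|u'(re^{i\omega})|_g^2\;r\log\frac1r\,dr\,d\omega.
\end{equation}

Consider the angles $\omega$ at distance at least $\pi\varepsilon/2$ from $\pi\mathbb Z$. They have measure $2\pi(1-\varepsilon)$ in $[0,2\pi]$. For such $\omega$ and $\xi=re^{i\omega}$ with $\frac12\leq r\leq1-\tau$, the number $(1+\xi)/(1-\xi)$ has modulus comparable to $1$ and real part comparable to $1-r$, with constants depending on $\varepsilon$. So for small $\tau$,
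\[
|\chi(\xi)|\asymp\tau,\qquad\re\chi(\xi)=|\chi(\xi)|^2\re\frac1{\chi(\xi)}\asymp\tau^2+\tau(1-r).
\]
By Lemma \ref{push}, the curve $r\mapsto u(re^{i\omega})$, $\frac12\leq r\leq1-\tau$, lies in $U_k$. It starts at depth at least $c\tau\geq\tau^{1+\varepsilon}$ and ends at depth at most $C\tau^2\leq\tau^{2-\varepsilon}$. Its length is therefore at least $\ell_k(\tau,\varepsilon)$. Since
\[
\int_{1/2}^{1-\tau}\frac{dr}{r\log(1/r)}\leq T,
\]
the Cauchy--Schwarz inequality shows that the inner integral in \eqref{jensen} is at least $\ell_k(\tau,\varepsilon)^2/T$ for these angles. The proposition follows from \eqref{eucl} and \eqref{jensen}.
\end{proof}

\subsection{Growth of the Metric and the Type}
We apply Proposition \ref{step} twice. The first application shows that $\mu$ tends to zero. This makes Lemma \ref{hopf} asymptotically sharp, and the second application then gives the optimal exponent.

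\begin{proof}[Proof of Theorem \ref{type}]
\emph{Step 1: a first decay estimate.} Use Proposition \ref{step} with $k=1$ and $\varepsilon=\frac14$, together with \eqref{rough} and $\mu(z')\leq C_0$. We get $\mu(z)\leq C\tau+C\exp(-cT/(\log T)^2)$. In particular,
\begin{equation}\label{weak}
\mu(z)\leq\frac1{\log(1/\delta(z))}\quad\text{for }z\in U_2\cap\Omega\text{ with }\delta(z)\text{ small}.
\end{equation}

\emph{Step 2: the sharp length estimate.} Let $x\in U_3\cap\Omega$ with $S=\log(1/\delta(x))$ large, and put
\[
V=\{y\in U_2\cap\Omega:\delta(y)<\delta(x)^{1/2}\}.
\]
By \eqref{weak}, $\mu\leq2/S$ on $V$. We claim that $\overline{B_g(x,2\sqrt S)}\subset V$. Otherwise some curve from $x$ of $g$-length at most $2\sqrt S$ leaves $V$. Up to its first exit it has Euclidean length at most $4/\sqrt S$, so it does not reach $\partial U_2$. Hence it reaches the level $\delta=\delta(x)^{1/2}$. By \eqref{rough} with $\tau=\delta(x)^{1/2}$, its length is at least $cS/\log S>2\sqrt S$, a contradiction.

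Fix $0<\varepsilon\leq\frac14$. At the points of an arc in $U_3$ as in \eqref{cut} we have $S\geq T$. By the claim, we may take $R=\sqrt T$ and $\theta=2/T$ there. Then \eqref{cut} reads $(1-2\varepsilon)T\leq(\ell+\sqrt T)(\sqrt a+o(1))$ as $\tau\to0$. Thus, for small $\tau$,
\begin{equation}\label{fine}
\ell_3(\tau,\varepsilon)\geq(1-3\varepsilon)\frac T{\sqrt a}.
\end{equation}

\emph{Step 3: iteration.} Let $0<\kappa<b/a$. By Lemma \ref{berger}, $\kappa<\frac12$. Choose $\varepsilon$ so that $\kappa'=(1-\varepsilon)(1-3\varepsilon)^2b/a>\kappa$. For $z\in U_4\cap\Omega$ with $\delta(z)=\tau^2$ small, Proposition \ref{step} and \eqref{fine} give $\mu(z)\leq C\tau+C\tau^{\kappa'}\mu(z')$. For the function $N=\mu\,\delta^{-\kappa}$ this implies
\begin{equation}\label{iter}
N(z)\leq C\tau^{1-2\kappa}+C\tau^{\kappa'-\kappa}N(z')\leq\tfrac12+\tfrac12N(z'),
\end{equation}
provided that $\tau\leq\tau_*$, where $\tau_*\leq\min\{1/8,d/64\}$ is a fixed small number.

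Start from $z_0\in U_5\cap\Omega$. Write $\delta(z_j)=\tau_j^2$, and put $z_{j+1}=z_j'$ as long as $\tau_j\leq\tau_*$. Then $\tau_{j+1}^2\geq\tau_j/2\geq4\tau_j^2$. So the process stops after finitely many steps, and the total displacement is at most $2\tau_*$. In particular all the points stay in $U_4$. At the last point $N\leq C_0\tau_*^{-2\kappa}$. By \eqref{iter}, $N(z_0)\leq\max\{1,C_0\tau_*^{-2\kappa}\}$. This proves \eqref{holder} on $U_5\cap\Omega$.

\emph{Step 4: the type.} Let $\varphi$ be a nonconstant holomorphic germ with $\varphi(0)=p$ and $\rho\circ\varphi=O(|\varphi-p|^m)$. If $\varphi-p$ vanishes to order $k$, then $|\rho(\varphi(\zeta))|\leq C_1|\zeta|^{km}$ for some $C_1>0$. Let $\nu$ be the inward unit normal at $p$. For small $r>0$ put $t=4C_1r^{km}$ and $u(\zeta)=\varphi(r\zeta)+t\nu$. Then $-2t\leq\rho\circ u\leq-t/4$ on $\D$, so $u(\D)\subset U_5\cap\Omega$. By \eqref{ahlfors} and \eqref{holder},
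\[
cr^k\leq|u'(\tfrac12)|\leq C\mu(u(\tfrac12))\leq Cr^{km\kappa}.
\]
Letting $r\to0$ gives $m\kappa\leq1$, and letting $\kappa\to b/a$ gives $m\leq a/b$.
\end{proof}

\begin{rmk}
The Euclidean lower bound cannot be dropped from Theorem \ref{type}, as a classical example shows. The map $(z,w)\mapsto(zw,w)$ sends the unbounded domain $\{\re w>|zw|^2\}$ biholomorphically onto $\{\re w>|z|^2\}\cong\B^2$. Yet the boundary of the first domain is smooth near the origin and contains the line $w=0$.
\end{rmk}

\section{Proof of Theorem \ref{main}}\label{sec4}
We need three more ingredients. The first is a standard fact about weakly pseudoconvex points, which we check under our regularity assumption.

\begin{lemma}\label{levi}
Let $\Omega$ be pseudoconvex with $\mathcal C^\gamma$ boundary, $2<\gamma\leq4$. If the Levi form is degenerate at $p$, then the type at $p$ is at least $\gamma$.
\end{lemma}

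\begin{proof}
Restrict a $\mathcal C^\gamma$ defining function $\rho$ to the complex affine plane through $p$ spanned by a Levi null vector and the normal. Use coordinates $(\zeta,w)$ centred at $p$ in which $\rho=\re w+O(|\zeta|^2+|w|^2)$. The coefficient of $|\zeta|^2$ vanishes. A substitution $w\mapsto w+c_2\zeta^2$ removes the harmonic quadratic terms of $\rho(\zeta,0)$. If $\gamma\leq3$, this gives $\rho(\zeta,0)=O(|\zeta|^\gamma)$.

If $\gamma>3$, a further substitution $w\mapsto w+c_3\zeta^3$ gives $\rho(\zeta,0)=\re(c\zeta^2\bar\zeta)+O(|\zeta|^\gamma)$ with $c\in\C$. For each small $\zeta$ there is a boundary point $(\zeta,w)$ with $w=O(|\zeta|^3)$. There $\rho_\zeta=O(|\zeta|^2)$, so the Levi form on the tangent vector $(1,-\rho_\zeta/\rho_w)$ equals $2\re(c\zeta)+o(|\zeta|)$. It is nonnegative, hence $c=0$.
\end{proof}

The other two ingredients turn conditions (3) and (4) into curvature bounds for the normalized Bergman metric $g_\Omega$.

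\begin{proposition}\label{quot}
For each $\eta>0$ there is $\epsilon=\epsilon(n,\eta)>0$ such that, if $\Omega\subset\C^n$ is a bounded pseudoconvex domain and $q_\Omega(z)\geq1-\epsilon$, then $|H(g_\Omega)+4|\leq\eta$ at $z$.
\end{proposition}

\begin{proof}
Suppose that $q_{\Omega_j}(z_j)\to1$ and that the conclusion fails at each $z_j$. Choose holomorphic maps $F_j:\B^n\to\Omega_j$ and $f_j:\Omega_j\to\B^n$ with $F_j(0)=z_j$, $f_j(z_j)=0$ and $|\det(f_j\circ F_j)'(0)|\to1$. By the theorems of Montel and Cartan, a subsequence of $f_j\circ F_j$ converges to a unitary map, which we may take to be the identity. In particular, for each $r<1$ the map $F_j$ is injective on $B_r(0)$ when $j$ is large. Put
\[
k_j(\zeta,\omega)=\Ker_{\Omega_j}(F_j(\zeta),F_j(\omega))\det F_j'(\zeta)\,\overline{\det F_j'(\omega)}.
\]
By \eqref{suita} and the monotonicity of the Bergman kernel, for $|\zeta|<r$ and large $j$,
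\[
\Ker_{\B^n}\big(f_j(F_j(\zeta)),f_j(F_j(\zeta))\big)\,|\det(f_j\circ F_j)'(\zeta)|^2\leq k_j(\zeta,\zeta)\leq\Ker_{B_r(0)}(\zeta,\zeta).
\]
So $k_j\to\Ker_{\B^n}$ locally uniformly on the diagonal. The functions $k_j$ are holomorphic in $(\zeta,\bar\omega)$, and $|k_j(\zeta,\omega)|^2\leq k_j(\zeta,\zeta)k_j(\omega,\omega)$. They form a normal family whose limits are determined by their diagonal values. Hence $k_j\to\Ker_{\B^n}$ with all derivatives, and $F_j^*g_{\Omega_j}\to g_{\B^n}$ smoothly near $0$. As $H(g_{\B^n})=-4$, this is a contradiction.
\end{proof}

\begin{proposition}\label{ratio}
For each $\eta>0$ there is $\epsilon=\epsilon(n,\eta)>0$ such that, if $\Omega\subset\C^n$ is a bounded domain with $g_\Omega$ complete and the inequalities in Theorem \ref{main}(4) hold near $\partial\Omega$, then $|H(g_\Omega)+4|\leq\eta$ near $\partial\Omega$.
\end{proposition}

\begin{proof}
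Suppose that the statement fails for domains $\Omega_j$ with $\epsilon_j\to0$, and write $g_j=g_{\Omega_j}$. By completeness there are points $z_j$ and unit vectors $v_j$ at $z_j$ such that $|H(g_j)(v_j)+4|>\eta$ and the inequalities hold on $B_{g_j}(z_j,10)$. On these balls, the ratios of $C_{\Omega_j}$, $K_{\Omega_j}$ and $|\cdot|_{g_j}$ tend to $1$ uniformly.

We begin with a compactness property.
\begin{itemize}
\item[$(*)$] If $\psi_j$ are holomorphic maps from a fixed ball about $0\in\C^k$ into $\Omega_j$, and the forms $\psi_j^*g_j$ are uniformly bounded, then a subsequence of $\psi_j^*g_j$ converges smoothly near $0$.
\end{itemize}
Take an orthonormal basis $e_0,e_1,\dots$ of the Bergman space of $\Omega_j$ with $e_m(\psi_j(0))=0$ for $m\geq1$. The Bergman metric is the pullback of the Fubini--Study metric under $[e_0:e_1:\cdots]$, see \cite{Kob}. So the image under $\psi_j$ of a fixed smaller ball is sent to within distance $\pi/4$ of $[1:0:\cdots]$. On that ball, $\Theta_j=(e_m/e_0)_{m\geq1}\circ\psi_j$ is a holomorphic map into the closed unit ball of $\ell^2$, and $\log(1+\|\Theta_j\|^2)$ is a potential for $(n+1)\psi_j^*g_j$. Cauchy's estimates give $(*)$. The same description of the Bergman metric gives the classical bound $H(g_j)\leq4(n+1)$.

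Next we bound the curvature from below. Take any $x_j\in B_{g_j}(z_j,1)$ and nonzero vectors $w_j$ at $x_j$. Choose discs $\varphi_j:\D\to\Omega_j$ with $\varphi_j(0)=x_j$, with $\varphi_j'(0)$ parallel to $w_j$, and with $K_{\Omega_j}(x_j,\varphi_j'(0))\to1$. Since $K_{\Omega_j}(\varphi_j,\varphi_j')\leq(1-|\zeta|^2)^{-1}$, the image of $\{|\zeta|\leq\frac12\}$ cannot leave $B_{g_j}(z_j,10)$ for large $j$. By $(*)$, along a subsequence $|\varphi_j'|^2_{g_j}$ converges smoothly near $0$ to a function $\phi$ with
\[
\phi(\zeta)\leq(1-|\zeta|^2)^{-2},\qquad\phi(0)=1.
\]
Hence $\Delta\log\phi(0)\leq8$, which says that $\phi|d\zeta|^2$ has curvature at least $-4$ at $0$. The curvature of $\varphi_j^*g_j$ at $0$ is at most $H(g_j)(w_j)$. This argument applies to every subsequence and every choice of $x_j,w_j$, so
\begin{equation}\label{below}
\liminf_{j\to\infty}\ \inf_{B_{g_j}(z_j,1)}H(g_j)\geq-4.
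\end{equation}

The curvature of $g_j$ is thus uniformly bounded on $B_{g_j}(z_j,1)$ for large $j$. Let $\psi_j:\B^n\to B_{g_j}(z_j,1)$ be given by Lemma \ref{chart}, and let $f_j:\Omega_j\to\D$ be extremal for $C_{\Omega_j}(z_j,v_j)$. Passing to a subsequence, we may assume that $\psi_j^*g_j$ converges smoothly near $0$ to a K\"ahler metric $g_\infty$, that $(d\psi_j)_0^{-1}v_j\to v$, and that $f_j\circ\psi_j\to f$ with $f(0)=0$. Near $0$ we have
\[
\frac{|df(w)|}{1-|f|^2}\leq|w|_{g_\infty},
\]
with equality for $w=v$ at $0$. Choose a holomorphic curve $u$ with $u(0)=0$ and $u'(0)=v$ such that $u^*g_\infty$ has curvature $H(g_\infty)(v)$ at $0$. The metric $u^*g_\infty$ dominates the pullback under $f\circ u$ of the Poincar\'e metric of curvature $-4$, with equality at $0$. Therefore $H(g_\infty)(v)\leq-4$. Together with \eqref{below} this gives $H(g_j)(v_j)\to-4$, a contradiction.
\end{proof}

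\begin{proof}[Proof of Theorem \ref{main}]
Choose $\eta>0$ with $\frac{4-\eta}{4+\eta}>\frac12+\frac1\gamma$. Let $\epsilon'\in(0,1)$ be admissible for this $\eta$ in both Propositions \ref{quot} and \ref{ratio}, and put $\epsilon=\epsilon'/(2n)$.
\medskip

\noindent$(1)\Longrightarrow(2),(3),(4)$: This is contained in Theorem \ref{known}.
\medskip

\noindent$(2),(3)\text{ or }(4)\Longrightarrow(5)$: The metric $g_\Omega$ is complete. By \eqref{sq}, each of (2) and (3) gives $q_\Omega\geq1-\epsilon'$ near $\partial\Omega$, and Proposition \ref{quot} applies. Under (4), Proposition \ref{ratio} applies. In each case $-4-\eta\leq H(g_\Omega)\leq-4+\eta$ near $\partial\Omega$, which gives (5).
\medskip

\noindent$(5)\Longrightarrow(6)$: By Lemma \ref{berger} we may take $b=(\lambda-\frac12)a>a/\gamma$.
\medskip

\noindent$(6)\Longrightarrow(1)$: By Remark \ref{yau}, Theorem \ref{type} applies at every boundary point. So the type is everywhere at most $a/b<\gamma$. By Lemma \ref{levi}, the Levi form is nowhere degenerate.
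\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
The domain is pseudoconvex by \cite{Oh1}. By Remark \ref{yau}, Theorem \ref{type} applies at every boundary point.
\end{proof}

\begin{rmk}\label{local}
Proposition \ref{quot} is a pointwise statement, and the Bergman metric of a bounded domain dominates a positive multiple of the Euclidean metric. So the proof above also shows the following. If $\Omega$ and $\epsilon$ are as in Theorem \ref{main}, and $s_\Omega\geq1-\epsilon$ or $q_\Omega\geq1-\epsilon$ near one point $p\in\partial\Omega$, then $\Omega$ is strongly pseudoconvex at $p$.
\end{rmk}

It remains to show that the curvature constants are optimal. We use the Calabi ansatz. For $n=2$ the metric below is, up to scale, the K\"ahler--Einstein metric studied by Bland \cite{Bla}. We keep the same profile in all dimensions.

\begin{proof}[Proof of Proposition \ref{sharp}]
Put $\beta=2/\gamma$, $A=(2+\beta)/3$, $A'=(1-\beta)/3>0$ and
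\[
\phi(y)=Ay^2-y+A'/y.
\]
Then $\phi(1)=0$, $\phi'(1)=\beta$ and $\phi$ is convex, so $0<\phi(y)\leq y^2$ for $y>1$. Define $y=y(X)>1$ for $X<0$ by $X=-\int_y^\infty ds/\phi(s)$, so that $y'=\phi(y)$. Let $\Psi$ be a primitive of $y(X)$. On $E_\gamma\setminus\{w=0\}$ put
\[
X=\beta^{-1}\log|w|^2-\log(1-|z|^2)<0,
\]
and let $g$ be the K\"ahler metric with $g_{j\bar k}=\partial_j\bar\partial_k\Psi(X)$. Explicitly,
\begin{equation}\label{ansatz}
|v|_g^2=y\,|dz(v)|^2_{g_{\B^{n-1}}}+\phi(y)\,|\partial X(v)|^2.
\end{equation}

The function $\beta X-\log(y-1)$ of $y$ is smooth at $y=1$. Hence $y$ is a smooth function of $t=e^{\beta X}=|w|^2(1-|z|^2)^{-\beta}$ up to $t=0$, where it has value $1$ and positive derivative. So $\Psi(X)=X+F(t)$ with $F$ smooth and $F'(0)>0$. Thus $-\log(1-|z|^2)+F(t)$ is also a potential, and $g$ extends to a K\"ahler metric on $E_\gamma$. By \eqref{ansatz}, $|dz(v)|_{g_{\B^{n-1}}}\leq|v|_g$ and $|dy(v)|\leq2y|v|_g$. Along a curve of finite length, $z$ therefore stays in a compact subset of $\B^{n-1}$ and $y$ stays bounded. Hence $g$ is complete.

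An automorphism $\Phi$ of $\B^{n-1}$ satisfies $1-|\Phi|^2=|j|^2(1-|z|^2)$ with $j$ holomorphic and zero free, and the map $(z,w)\mapsto(\Phi(z),j(z)^\beta w)$ preserves $X$. By this symmetry and by continuity, it is enough to compute the curvature where $z=0$ and $w\neq0$. In the local coordinates $z$ and $\xi=\beta^{-1}\log w$, the potential is
\[
\Psi(\xi+\bar\xi)+y|z|^2+\tfrac12(y+\phi(y))|z|^4+O(|z|^6),\qquad y=y(\xi+\bar\xi).
\]
Let $v_1$ be a unit vector in the $z$-directions and $v_2$ a unit vector in the $\xi$-direction. For unit vectors $v,v'$ we have $\Bis(v,v')=2\sum R_{i\bar jk\bar l}v_i\bar v_jv'_k\bar v'_l$, where
\[
R_{i\bar jk\bar l}=-\partial_k\bar\partial_lg_{i\bar j}+\sum g^{p\bar q}\,\partial_kg_{i\bar q}\,\bar\partial_lg_{p\bar j}.
\]
This gives
\begin{align*}
H(v_1)&=-4(y+\phi)/y^2=-4A-4A'y^{-3},\\
H(v_2)&=-2\phi''=-4A-4A'y^{-3},\\
\Bis(v_1,v_2)&=-2(\phi/y)'=-2A+4A'y^{-3}.
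\end{align*}
Components with unequal numbers of $z$ and $\bar z$ indices vanish, by invariance under $z\mapsto e^{i\theta}z$. Every unit vector has the form $v=\sqrt s\,v_1+\sqrt{1-s}\,v_2$ with $0\leq s\leq1$, and
\begin{align*}
H(v)&=s^2H(v_1)+4s(1-s)\Bis(v_1,v_2)+(1-s)^2H(v_2)\\
&=-4A-4A'y^{-3}\big(1-6s(1-s)\big).
\end{align*}
Since $y\geq1$ and $-\frac12\leq1-6s(1-s)\leq1$, we conclude that
\[
-4=-4A-4A'\leq H(g)\leq-4A+2A'=-4\Big(\frac12+\frac1\gamma\Big).
\]
Lemma \ref{berger} now gives $\Bis(g)\leq-4/\gamma$.
\end{proof}

\end{document}
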